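\documentclass[11pt]{article}
\usepackage{mathpazo}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\title{\vspace{-1.5cm}\bfseries Almost all plane curves have no integer points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $d\ge3$, we prove that $100\%$ of the equations $f(x,y)=0$ of degree $d$ have no integer solutions, although a positive proportion of them are soluble in the reals and modulo every integer. More precisely, among the equations of size (or height) at most $H$, the proportion of soluble ones is asymptotic to an explicit positive constant divided by $H$. The main step is a rigidity theorem for large solutions: if two general curves with the same leading form have very large integer points in the same direction, then the two curves, together with these points, differ only by a translation and a dilation.
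\end{abstract}

\section{Introduction}\label{sec:intro}

The project developed in \cite{book} examines Diophantine equations one at a time, starting from the smallest. For a two-variable equation
\begin{equation}\label{eq:main}
 f(x,y)=\sum_{i+j\le d}a_{ij}x^iy^j=0,\qquad a_{ij}\in\Z,
\end{equation}
the \emph{size} used there is $h(f)=\sum|a_{ij}|2^{i+j}$. Grechuk and Go \cite{GG} have recently settled all $243{,}145$ inequivalent two-variable equations with $h\le35$. Of these, $179{,}860$ are soluble, and each soluble one has a solution with $\min\{|x|,|y|\}\le767$. The hardest of the others were excluded by reciprocity certificates, found separately for each equation. It is natural to ask what happens when the size tends to infinity.

\begin{problem}\label{prob}
For fixed $d$, what proportion of the equations \eqref{eq:main} have an integer solution, and how large are their solutions?
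\end{problem}

Let $N=(d+1)(d+2)/2$ be the number of coefficients in \eqref{eq:main}. The \emph{height} of a polynomial is the largest absolute value of its coefficients. We write $\cF(H)$ for the set of polynomials \eqref{eq:main} of height at most $H$, and $|P|=\max\{|x|,|y|\}$ for a point $P=(x,y)$.

The answer to Problem~\ref{prob} is easy to guess. A given integer point $P\ne0$ is a zero of a proportion of about $H^{-1}|P|^{-d}$ of $\cF(H)$. For $d\ge3$ the sum over $P$ converges, so the soluble equations should form a proportion of order $1/H$. However, the estimate for a single point breaks down once $|P|$ exceeds a fixed power of $H$. Nothing in this calculation prevents every equation from having one enormous solution. Neither does Siegel's finiteness theorem \cite{Siegel}, nor do bounds for the number of integer points on an individual curve, such as those of Corvaja and Zannier \cite{CZ}.

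For rational points, Poonen and Voloch \cite{PV} conjectured that $100\%$ of the projective hypersurfaces of degree $d>n+1$ in $\mathbb P^n$ are insoluble. For plane curves this is the range $d\ge4$. The complementary part of their conjecture, on Fano hypersurfaces, was proved by Browning, Le Boudec and Sawin \cite{BLS} except for cubic surfaces. Results on insolubility have mostly given positive proportions. Bhargava \cite{Bh} showed that a positive proportion of plane cubics fail the Hasse principle, while a positive proportion have a rational point. Failure of the integral Hasse principle for a positive proportion was proved by Thorne \cite{Th} in a family of curves of genus $3$, and by Akhtari and Bhargava \cite{AB} for Thue equations. For Thue equations, Faye \cite{Faye} reached $100\%$ on average over the right-hand side. We do not know of any $d\ge3$ for which almost all equations \eqref{eq:main} had been proved insoluble.

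This work solves Problem~\ref{prob} for every $d\ge3$. Fix any norm $\|\cdot\|$ on the real polynomials of degree at most $d$, for example the size or the height. For $P\in\Z^2$, let $\mu(P)$ be the $(N-1)$-dimensional volume of the set of real $f$ with $\|f\|\le1$ and $f(P)=0$, the coordinates being the coefficients other than $a_{00}$.

\begin{theorem}\label{th:main}
Let $d\ge3$. The number of polynomials \eqref{eq:main} with $\|f\|\le H$ that have an integer zero is
\[
 \sigma H^{N-1}+O\bigl(H^{N-1-1/100}\bigr),\qquad\text{where}\quad
 0<\sigma=\sum_{P\in\Z^2}\mu(P)<\infty .
\]
All but $O(H^{N-1-1/100})$ of them have exactly one integer zero.
\end{theorem}

The total number of polynomials with $\|f\|\le H$ has order $H^N$, so almost all equations are insoluble. Congruences and signs do not account for this.

\begin{corollary}\label{cor:hasse}
Let $d\ge3$. A positive proportion of the equations \eqref{eq:main} are soluble in the reals and modulo every integer, and $100\%$ of these have no integer solutions.
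\end{corollary}

Theorem~\ref{th:main} is deduced from the following estimate, which measures how often a search up to $T$ misses a solution.

\begin{theorem}\label{th:tail}
Let $d\ge3$, $H\ge2$ and $T\ge1$. The number of $f\in\cF(H)$ that have an integer zero $P$ with $|P|>T$ is
$O\bigl(H^{N-1}(T^{2-d}+H^{-1/100})\bigr)$.
\end{theorem}

To control enormous solutions, we compare \emph{different} equations. The points at infinity of the curve \eqref{eq:main} depend only on its \emph{leading form} $F$, the homogeneous part of degree $d$, and many equations share the same $F$. Call two pairs $(f_1,P_1)$ and $(f_2,P_2)$ \emph{equivalent} if
\begin{equation}\label{eq:equiv}
 f_2(\lambda x+a,\lambda y+b)=\lambda^df_1(x,y),\qquad P_2=\lambda P_1+(a,b)
\end{equation}
for some rational numbers $\lambda\ne0$, $a$, $b$. Call $f$ \emph{general} if it lies outside a certain proper Zariski closed set $Z$, which depends only on $d$ and is defined in Section~\ref{sec:general}.

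\begin{theorem}\label{th:rigid}
For every $d\ge3$ there is a constant $C$ with the following property. Fix $H\ge2$ and a form $F$. Consider all pairs $(f,P)$ in which $f\in\cF(H)$ is general with leading form $F$, and $P$ is an integer zero of $f$ with $|P|>H^C$. These pairs fall into at most $d$ equivalence classes.
\end{theorem}

The proof starts with the Thue--Siegel method \cite{Bo} on the product of two curves. The closest earlier work is that of Gasbarri \cite{Ga}, who developed this method for two fixed curves and bounded the height of one point in terms of the height of the other, with constants depending on the curves. We need constants depending only on $d$, so we give a full proof. We then use the auxiliary polynomial for a further purpose. It produces a correspondence between the two curves, an argument of Runge type \cite{Ru} shows that this correspondence respects the points at infinity, and differentials of the third kind force it to be an isomorphism.

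The paper has five further sections. Section~\ref{sec:geometry} contains the geometry of correspondences. Section~\ref{sec:large} proves Theorem~\ref{th:rigid}. Section~\ref{sec:medium} treats the solutions with $|P|\le H^C$ by elementary counting. Section~\ref{sec:count} combines these results, and Section~\ref{sec:open} discusses the limits of the method.

Throughout, $d\ge3$ and $H\ge2$, and we put $\phi(s)=F(1,s)$. Implied constants depend only on $d$ and, where they occur, on the norm and on an arbitrarily small $\eps>0$.

\section{Curves with the same points at infinity}\label{sec:geometry}

In this section all polynomials have complex coefficients and degree at most $d$.

\subsection{General polynomials}\label{sec:general}

Call $f$ \emph{regular} if its leading form is a product of $d$ pairwise non-proportional linear forms and the projective closure $\cC_f$ of the curve $f=0$ is smooth. Then $f$ is irreducible, and $\cC_f$ has genus $g=(d-1)(d-2)/2$ and $d$ points at infinity. Call $f$ \emph{minimal} if it is regular and no morphism of degree at least $2$ from $\cC_f$ to a smooth projective curve is totally ramified at all these $d$ points. Let $Z$ be the Zariski closure of the set $Z_0$ of polynomials that are not minimal. In particular, general polynomials are minimal.

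\begin{lemma}\label{lem:Z}
The set $Z$ is defined over $\Q$, and it is invariant under invertible affine substitutions and multiplication by nonzero constants. It is not the whole space, and it contains no hyperplane.
\end{lemma}

\begin{proof}
The set $Z_0$ is invariant under these operations and under all automorphisms of $\CC$. This gives the first sentence.

Let $\varphi:\cC_f\to\cD$ have degree $k\ge2$ and be totally ramified at the points at infinity. If $\cD$ has genus $g_0$, the Riemann--Hurwitz formula gives
\[
 2g-2+d\ge k(2g_0-2+d).
\]
Hence $g_0<g$ and $k\le d(d-2)$. So $\cD$ embeds in $\mathbb P^3$ with bounded degree, and the graph of $\varphi$ is a curve of bounded degree in $\mathbb P^2\times\mathbb P^3$. Such data are parametrized by a constructible set, so $Z_0$ is constructible by Chevalley's theorem. To prove that $Z$ is not the whole space, it is therefore enough to prove that the minimal polynomials are Zariski dense.

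Fix a regular $f$, and let $J$ be the Jacobian of $\cC_f$. Call a pair of points $Q,Q'\in\cC_f$ special if a nonzero multiple of $Q-Q'$ lies in a proper abelian subvariety of $J$. If $\varphi$ is as above, any two points at infinity form a special pair, because $k(Q-Q')\in\varphi^*\mathrm{Jac}(\cD)$ and $g_0<g$. Now $J$ has countably many abelian subvarieties and is generated by the differences $Q-Q'$. So the special pairs form a countable union of proper closed subsets of $\cC_f\times\cC_f$. Consequently, the lines that meet $\cC_f$ transversally and contain a non-special pair are dense among all lines. Moving such a line to infinity by a projective transformation gives a minimal polynomial. Hence $f$ is in the closure of the minimal polynomials. Since the regular polynomials are dense, so are the minimal ones.

Finally, a hyperplane contained in $Z$ would be a component of $Z$, and hence invariant under the connected group of affine substitutions and scalings. It would be the kernel of a linear functional that is multiplied by a constant under each substitution. Translations act unipotently, so they fix this functional. It then vanishes on all partial derivatives, that is, on all polynomials of degree less than $d$. This gives a $\mathrm{GL}_2$-invariant hyperplane in the space of binary forms of degree $d$, which is impossible because that representation is irreducible.
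\end{proof}

\subsection{Correspondences that respect infinity}

\begin{proposition}\label{prop:corr}
Let $f_1,f_2$ be minimal polynomials with the same leading form $F$, where $F(0,1)=1$. Let $x_1,y_1,x_2,y_2$ be meromorphic functions on a compact connected Riemann surface $\Gamma$, with $f_i(x_i,y_i)=0$. Suppose that $x_1$ and $x_2$ have the same nonempty set of poles $\Sigma$, that all poles of $x_i$ have the same order $e_i$, and that $y_1/x_1=y_2/x_2$ at every point of $\Sigma$. Then there are complex numbers $\lambda\ne0$, $a$, $b$ such that
\[
 x_2=\lambda x_1+a,\qquad y_2=\lambda y_1+b,\qquad
 f_2(\lambda x+a,\lambda y+b)=\lambda^df_1(x,y).
\]
\end{proposition}

\begin{proof}
Put $\cC_i=\cC_{f_i}$. The points at infinity of $\cC_i$ are indexed by the roots $\alpha$ of $\phi$: at $\infty_\alpha$, the function $x$ has a simple pole and $y/x=\alpha$. Let $\pi_i=(x_i,y_i):\Gamma\to\cC_i$. By assumption, $\pi_1^{-1}(\infty_\alpha)=\pi_2^{-1}(\infty_\alpha)$ for every $\alpha$, and $\pi_i$ has ramification index $e_i$ at every point of $\Sigma$.

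For $\alpha\ne\beta$, let $\omega_i^{\alpha\beta}$ be the differential on $\cC_i$ with purely imaginary periods whose only poles are simple poles at $\infty_\alpha$ and $\infty_\beta$, with residues $1$ and $-1$. Then
\begin{equation}\label{eq:diff}
 e_1^{-1}\pi_1^*\omega_1^{\alpha\beta}=e_2^{-1}\pi_2^*\omega_2^{\alpha\beta},
\end{equation}
because the difference of the two sides is holomorphic and has purely imaginary periods.

Take three distinct roots $\alpha,\beta,\gamma$. The function $\rho=\omega_1^{\alpha\beta}/\omega_1^{\alpha\gamma}$ is nonconstant, and by \eqref{eq:diff} it belongs to the subfield $\CC(\cC_1)\cap\CC(\cC_2)$ of $\CC(\Gamma)$. This subfield is therefore the function field of a smooth projective curve $\cD$, and we obtain morphisms $\varphi_i:\cC_i\to\cD$. Dividing \eqref{eq:diff} by $d\rho$, we see that each of our differentials is the pullback under $\varphi_i$ of a differential on $\cD$. Its set of poles is thus a union of fibres of $\varphi_i$. Hence
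$\{\infty_\alpha\}=\{\infty_\alpha,\infty_\beta\}\cap\{\infty_\alpha,\infty_\gamma\}$
is a fibre, for every $\alpha$. By minimality, both $\varphi_i$ are isomorphisms.

It follows that $x_2$ and $y_2$ are regular functions on the smooth affine curve $f_1=0$, with at most simple poles at infinity. Write each of them as a polynomial in $x_1,y_1$ of degree less than $d$ in $y_1$. The top homogeneous part of such a polynomial cannot vanish at all $d$ points $(1,\alpha)$, so its total degree is at most $1$. Thus $(x_2,y_2)$ is an affine function of $(x_1,y_1)$. Its linear part has every $(1,\alpha)$ as an eigenvector with nonzero eigenvalue, so it is a scalar $\lambda\ne0$. Finally, $f_2(\lambda x+a,\lambda y+b)$ is divisible by $f_1$ and has leading form $\lambda^dF$.
\end{proof}

\section{Large solutions}\label{sec:large}

This section proves Theorem~\ref{th:rigid}. We may assume that $F(0,1)=1$. Indeed, choose an integer $0\le j\le d$ with $a=F(j,1)\ne0$, replace every $f$ by $a^{d-1}f(x+jy/a,y/a)$, and replace every zero $(x,y)$ by $(x-jy,ay)$. The new polynomials are general, have integer coefficients and have height $H^{O(1)}$. The zeros become smaller by at most a bounded factor, and equivalence is unaffected.

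\subsection{Branches at infinity}\label{sec:branches}

We begin with a simple case of Eisenstein's theorem on algebraic power series.

\begin{lemma}\label{lem:eis}
Let $R$ be a subring of $\CC$, let $G\in R[t,w]$, and let $G(t_0,w_0)=0$ with $t_0,w_0\in R$. Let $D\ne0$ be a multiple of $G_w(t_0,w_0)$ in $R$. Then the solution $w(t)$ of $G=0$ with $w(t_0)=w_0$ satisfies $w(t_0+D^2\tau)\in R[[\tau]]$.
\end{lemma}

\begin{proof}
Substitute $t=t_0+D^2\tau$ and $w=w_0+Dz$, and divide by $D\,G_w(t_0,w_0)$. The equation becomes $z=E(\tau,z)$, where $E$ lies in the ideal $(\tau,z^2)$ of $R[\tau,z]$. Iteration gives $z\in\tau R[[\tau]]$.
\end{proof}

Let $f\in\cF(H)$ be regular, with $F(0,1)=1$. The polynomial $G(t,w)=t^df(1/t,w/t)$ is monic in $w$, and $G(0,w)=\phi(w)$. Its discriminant with respect to $w$ is an integer polynomial in $t$ of bounded degree and height $H^{O(1)}$, with constant term $D=\operatorname{disc}\phi\ne0$. Hence there is $\kappa=\kappa(d)$ such that, on the disc $|t|\le H^{-\kappa}$, the roots of $G$ are distinct and are given by holomorphic functions $w_\alpha(t)$ with
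\[
 w_\alpha(0)=\alpha,\qquad |w_\alpha(t)|\le H^{\kappa}.
\]
Here $\alpha$ runs over the roots of $\phi$. Since $\phi'(\alpha)$ divides $D$ in $\Z[\alpha]$, Lemma~\ref{lem:eis} gives $w_\alpha(D^2\tau)\in\Z[\alpha][[\tau]]$. Replacing $\alpha$ by a conjugate replaces the Taylor coefficients by their conjugates.

Every zero $(x,y)$ of $f$ with $|x|\ge H^\kappa$ satisfies $y=xw_\alpha(1/x)$ for exactly one $\alpha$. We then say that the zero \emph{belongs to} $\alpha$. Note also that every zero satisfies $|y|\ll H\max\{1,|x|\}$.

\subsection{The Thue--Siegel step}

\begin{proposition}\label{prop:TS}
There is a constant $C_1=C_1(d)$ with the following property. Let $f_1,f_2\in\cF(H)$ be regular with the same leading form $F$, where $F(0,1)=1$. Let $(x_i,y_i)$ be an integer zero of $f_i$. Suppose that both zeros belong to the same root $\alpha$, and that $H^{C_1}\le|x_1|\le|x_2|$. Then
\[
 \Phi(x_1,y_1,x_2,y_2)=0
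\]
for some nonzero $\Phi\in\Z[X_1,Y_1,X_2,Y_2]$ of total degree $O(1)$ and height $H^{O(1)}$, whose degree in each of $Y_1,Y_2$ is less than $d$.
\end{proposition}

\begin{proof}
We take $C_1$ sufficiently large; the implied constants in the proof do not depend on it. Let $w_1,w_2$ be the functions $w_\alpha$ for $f_1,f_2$. Put
\[
 n=100d,\qquad m=\left\lfloor\frac{n\log|x_2|}{\log|x_1|}\right\rfloor\ge n,\qquad U=|x_1|^m,
\]
so that $H^{C_1m}\le U\le|x_2|^n\le U^{1+1/n}$.

\emph{Step 1: the auxiliary polynomial.}
We look for $\Phi$ of degree less than $m$ in $X_1$, less than $n$ in $X_2$, and less than $d$ in each of $Y_1,Y_2$. It has $d^2mn$ unknown coefficients. The function
\[
 \Theta(t_1,t_2)=t_1^{m+d}t_2^{n+d}\,
 \Phi\left(\frac1{t_1},\frac{w_1(t_1)}{t_1},\frac1{t_2},\frac{w_2(t_2)}{t_2}\right)
 =\sum_{k_1,k_2\ge0}b_{k_1k_2}t_1^{k_1}t_2^{k_2}
\]
is holomorphic for $|t_1|,|t_2|\le H^{-\kappa}$. We require that
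\begin{equation}\label{eq:index}
 b_{k_1k_2}=0\qquad\text{whenever}\quad k_1/m+k_2/n<2.2.
\end{equation}
The number of such pairs $(k_1,k_2)$ is at most $\frac12(2.2+2/n)^2mn<2.5\,mn$.

For each of these pairs, $D^{2(k_1+k_2)}b_{k_1k_2}$ is a linear form in the unknowns with coefficients in $\Z[\alpha]$. By Cauchy's inequality, all conjugates of these coefficients have absolute value at most $H^{O(m)}$. Multiplying by $1,\alpha,\dots,\alpha^{d-1}$ and taking traces from $\Q(\alpha)$ to $\Q$, we replace each condition by $d$ equations with integer coefficients bounded by $H^{O(m)}$. This is where we use that the two zeros belong to the same root. The number of equations is at most $2.5\,dmn\le\frac56d^2mn$. By Siegel's lemma, there is a nonzero integer solution $\Phi$ of height $H^{O(m)}$.

\emph{Step 2: vanishing at the given points.}
On the disc $|X-x_1|\le1$, put
\[
 y(X)=Xw_1(1/X),\qquad \Psi(X)=\Phi(X,y(X),x_2,y_2),
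\]
so that $y(x_1)=y_1$. Let $t_1=1/X$ and $t_2=1/x_2$. Cauchy's inequality gives $|b_{k_1k_2}|\le H^{O(m)}H^{\kappa(k_1+k_2)}$, and for large $C_1$ we have $H^\kappa|t_i|\le\frac12|x_i|^{-0.99}$. Hence \eqref{eq:index} implies
\[
 |\Theta(t_1,t_2)|\le H^{O(m)}U^{-0.99\cdot2.2}\le H^{O(m)}U^{-2.17}.
\]
Also $|X|^{m+d}|x_2|^{n+d}\le H^{O(m)}U^{2.03}$. Therefore $|\Psi(X)|\le U^{-1/10}$ on the whole disc, and the same bound holds for every Taylor coefficient of $\Psi$ at $x_1$.

The integer $\Delta=(\partial f_1/\partial y)(x_1,y_1)$ is nonzero, and $|\Delta|\le H^{O(1)}|x_1|^{d-1}\le|x_1|^d$. By Lemma~\ref{lem:eis}, the $r$th Taylor coefficient of $\Psi$ becomes an integer after multiplication by $\Delta^{2r}$. This integer has absolute value at most $|x_1|^{2dr-m/10}$. Hence
\begin{equation}\label{eq:order}
 \operatorname{ord}_{x_1}\Psi\ge\frac m{20d}.
\end{equation}
In particular, $\Phi(x_1,y_1,x_2,y_2)=0$. It remains to prove that $m=O(1)$.

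\emph{Step 3: bounding $m$.}
If a nonzero integer $u$ is a root of multiplicity $r$ of a nonzero integer polynomial, then $u^r$ divides the lowest nonzero coefficient, so $|u|^r$ is at most the height. We use this observation twice.

Suppose first that $\Phi(X_1,Y_1,x_2,y_2)$ is the zero polynomial. Regard $\Phi$ as a polynomial in $X_1,Y_1$, and choose a nonzero coefficient in $\Z[X_2,Y_2]$. It vanishes at $(x_2,y_2)$, and it is coprime to $f_2$ because its degree in $Y_2$ is less than $d$. Its resultant with $f_2$ with respect to $Y_2$ is nonzero, has height $H^{O(m)}$, and vanishes at $x_2$. So $|x_2|\le H^{O(m)}$, which contradicts $|x_2|\ge H^{C_1m/n}$.

Now regard $\Phi$ as a polynomial in $X_2,Y_2$. Among its coefficients choose a basis $A_1,\dots,A_\ell\in\Z[X_1,Y_1]$ of their linear span; here $\ell\le dn$. The functions $A_i(X,y(X))$ are linearly independent over $\CC$, since $f_1$ is absolutely irreducible of degree $d$ in $y$. By the previous paragraph, $\Psi$ is a nontrivial linear combination of them. By \eqref{eq:order}, their Wronskian $W$, which is not identically zero, vanishes at $x_1$ to some order $r\ge m/(20d)-dn$.

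Let $\partial=f_{1,y}\,\partial_{X_1}-f_{1,x}\,\partial_{Y_1}$, and let $W^*$ be the determinant of the matrix $(\partial^{\,j-1}A_i)_{1\le i,j\le\ell}$. This is an integer polynomial of degree $O(m)$ in $X_1$, degree $O(1)$ in $Y_1$, and height $H^{O(m)}$. On the branch $(X,y(X))$ it equals $f_{1,y}^{\,\ell(\ell-1)/2}W$, so it is coprime to $f_1$. The resultant of $f_1$ and $W^*$ with respect to $Y_1$ is thus a nonzero integer polynomial of height $H^{O(m)}$. It is the product of the values of $W^*$ on the $d$ branches, all of which are holomorphic at $x_1$, so it vanishes there to order at least $r$. Hence $|x_1|^r\le H^{O(m)}$, and $r\le m/(40d)$ for large $C_1$. Comparing the two bounds for $r$, we get $m\le40d^2n$.
\end{proof}

\subsection{The Runge step}

Proposition~\ref{prop:TS} places the pair of solutions on a curve inside $\cC_{f_1}\times\cC_{f_2}$. To study this curve without tracking heights, we use an ultrapower, in which a very large point becomes a generic point. This device goes back to Robinson and Roquette \cite{RR}.

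\begin{proof}[Proof of Theorem~\ref{th:rigid}]
Suppose that no constant $C$ works. Among any $d+1$ large zeros, two belong to the same root. So for every positive integer $\nu$ there are an integer $H\ge2$, general polynomials $f_1,f_2$, and zeros $P_i=(x_i,y_i)$ as in Proposition~\ref{prop:TS}, such that $|x_1|\ge H^\nu$ and the pairs $(f_1,P_1)$, $(f_2,P_2)$ are not equivalent.

Fix a nonprincipal ultrafilter on the set of indices $\nu$, and let $\Z^*\subset\Q^*$ be the corresponding ultrapowers of $\Z$ and $\Q$. Our sequences define elements $H,x_i,y_i\in\Z^*$ and polynomials $f_1,f_2,\Phi$ over $\Z^*$; here we use that the degree of $\Phi$ is bounded. In the ordered field $\Q^*$ put
\[
 \cO=\{z:|z|\le H^j\text{ for some }j\},\qquad
 \mathfrak m=\{z:|z|<H^{-j}\text{ for all }j\},
\]
where $j$ runs over the ordinary positive integers. Then $\cO$ is a valuation ring with maximal ideal $\mathfrak m$. We have $x_1,x_2\notin\cO$. Since $w_1(0)=w_2(0)$, Cauchy's inequality also gives
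\begin{equation}\label{eq:same}
 y_1/x_1-y_2/x_2\in\mathfrak m.
\end{equation}

Let $K\subset\cO$ be the field of fractions of $\Z^*\cap\cO$. It contains the coefficients of $f_1,f_2,\Phi$. By the rational root test, $K$ is algebraically closed in $\Q^*$. In particular, $x_1$ and $x_2$ are transcendental over $K$. Put $A=K[x_1,y_1,x_2,y_2]\subset\Q^*$. Every element of $A$ is an element of $\Z^*$ divided by a nonzero element of $\Z^*\cap\cO$. Therefore
\begin{equation}\label{eq:runge}
 A\cap\mathfrak m=\{0\}.
\end{equation}

The cardinality of $K$ is at most the continuum, so we may embed $K$ in $\CC$. Since $Z$ is defined over $\Q$, the polynomials $f_1,f_2$ are then general. Hence $K[X_1,Y_1,X_2,Y_2]/(f_1,f_2)$ is an integral domain of dimension $2$. The image of $\Phi$ in it is nonzero, because $\Phi$ has degree less than $d$ in $Y_1$ and $Y_2$, but its image in $A$ is zero. So the field of fractions $L$ of $A$ is a function field in one variable over $K$. The ring $\cO\cap L$ defines a place $v$ of $L$, which is a pole of $x_1$ and of $x_2$.

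We claim that $x_1$ and $x_2$ have no other poles. Suppose that $v'\ne v$ is a pole of one of them. By the Riemann--Roch theorem, some nonzero $z\in L$ vanishes at $v$ and has no pole except $v'$. Every valuation ring of $L$ containing $A$ then contains $z$, so $z$ is integral over $A$. Hence there is a nonzero $c\in A$ such that $cz^j\in A$ for all $j\ge0$. For large $j$ we have $cz^j\in\mathfrak m$, which contradicts \eqref{eq:runge}.

Since $K$ is algebraically closed in $L$, extending the constants to $\CC$ gives the function field of a compact connected Riemann surface $\Gamma$. The poles of $x_i$ on $\Gamma$ are exactly the points above $v$, and they all have order $-v(x_i)$. By \eqref{eq:same}, $y_1/x_1=y_2/x_2$ at these points. Proposition~\ref{prop:corr} now gives \eqref{eq:equiv} with $\lambda,a,b\in\CC$. Because $L$ and $\CC$ are linearly disjoint over $K$, the relations $x_2=\lambda x_1+a$ and $y_2=\lambda y_1+b$ force $\lambda,a,b\in K\subset\Q^*$. Thus \eqref{eq:equiv} holds with rational $\lambda,a,b$ for all $\nu$ in some set of the ultrafilter. This contradicts the choice of the pairs.
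\end{proof}

\section{Small and medium solutions}\label{sec:medium}

From now on, $C$ is the constant in Theorem~\ref{th:rigid}, and $H$ is sufficiently large. Small solutions are covered by the following observation.

\begin{lemma}\label{lem:digits}
Fix $P=(x,y)\in\Z^2$ with $x\ne0$, and fix all coefficients of $f\in\cF(H)$ except the coefficients $c_0,\dots,c_k$ of $1,x,\dots,x^k$. Then $f(P)=0$ for at most $(1+2H/|x|)^k$ choices of $c_0,\dots,c_k$.
\end{lemma}

\begin{proof}
The sum $\sum c_ix^i$ is prescribed. So each of $c_0,\dots,c_{k-1}$ is determined modulo $x$ by the preceding ones, and then $c_k$ is determined.
\end{proof}

The rest of the section proves the following bound for medium solutions.

\begin{proposition}\label{prop:medium}
Let $H^{7/5}\le B\le H^C$. The number of $f\in\cF(H)$ that have an integer zero with
\begin{equation}\label{eq:range}
 B\le|x|\le2B,\qquad|y|\le|x|
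\end{equation}
is $O(H^{N-1-1/80+\eps})$.
\end{proposition}

The idea is that such a zero lies in a thin strip around an asymptote. The strip depends only on the two highest homogeneous parts of $f$, and its integer points lie on few lines.

\subsection{Leading forms that are close to degenerate}

The strip is wider when $\phi$ is close to having a double root. We measure this by
\[
 \eta=\eta(F)=\min_{-1\le s\le1}\max\bigl\{|\phi(s)/H|^{1/2},\ |\phi'(s)/H|\bigr\}\ll1.
\]

\begin{lemma}\label{lem:eta}
Among the integer forms $F$ of degree $d$ and height at most $H$, there are $O(H^{d-1/10})$ with $\eta\le H^{-3/5}$. Moreover, for $H^{-3/5}\le t\ll1$,
\begin{equation}\label{eq:etasum}
 \sum_{F:\ H^{-3/5}<\eta\le t}\eta^{-3/2}\ll H^{d+1}\bigl(t^{1/2}+H^{-1/10}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Write $\phi=\sum a_is^i$ and fix $a_2,\dots,a_d$. If $\eta\le t$, then by Taylor's formula one of the $O(1/t)$ multiples $s_0$ of $t$ in $[-1,1]$ satisfies
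\[
 \phi(s_0)\ll t^2H,\qquad\phi'(s_0)\ll tH.
\]
For each $s_0$ this leaves $O(tH)$ values of $a_1$, and then $O(1+t^2H)$ values of $a_0$. So $O(H^{d+1}(t^2+H^{-1}))$ forms have $\eta\le t$, and \eqref{eq:etasum} follows by summing over dyadic ranges of $\eta$.

Now take $t=H^{-3/5}$. For each $s_0$, the coefficient $a_1$ lies in an interval of length $O(H^{2/5})$ and determines $a_0$. If two admissible values of $a_1$ differ by $k$, then $ks_0$ is within $O(H^{-1/5})$ of an integer. For each $1\le k\le H^{1/10}$ this happens for $O(H^{2/5})$ points $s_0$, and all these points together contribute $O(H^{1/10+2/5+2/5})$ pairs $(a_0,a_1)$. For any other $s_0$, the admissible values of $a_1$ are more than $H^{1/10}$ apart. These points contribute $O(H^{3/5+3/10})$ pairs. In total there are $O(H^{9/10})$ pairs, as required.
\end{proof}

\subsection{Covering the solutions by lines}

\begin{lemma}\label{lem:lines}
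Fix the homogeneous parts of $f\in\cF(H)$ of degrees $d$ and $d-1$, and suppose that $\eta>H^{-3/5}$. Then all integer zeros satisfying \eqref{eq:range} lie in at most $d$ fixed strips
\begin{equation}\label{eq:strip}
 y-\alpha x-\beta\ll\eta^{-3}/B,\qquad\text{where}\quad\alpha\ll1,\quad\beta\ll\eta^{-1}.
\end{equation}
The integer points of each strip with $|x|\le2B$ lie on $O(\eta^{-3/2})$ lines $qy=px+r$, where $p,q,r\ll B^2$ are integers, $q\ge1$ and $\gcd(p,q)=1$.
\end{lemma}

\begin{proof}
Let $\psi(s)$ be the part of degree $d-1$ evaluated at $(1,s)$. At a zero, $s=y/x$ satisfies
\begin{equation}\label{eq:approx}
 \phi(s)+\psi(s)/x\ll H/B^2.
\end{equation}
Since $\eta^2B>H^{1/5}$, we have $\phi(s)\ll H/B=o(\eta^2H)$. The definition of $\eta$ then gives $|\phi'(s)|\ge\eta H$. As $\phi''\ll H$ on $[-2,2]$, the inequality $|\phi'|\ge\eta H/2$ persists up to a distance $\gg\eta$ from $s$. So $\phi$ has a real root $\alpha$ with $s-\alpha\ll1/(\eta B)$ and $|\phi'(\alpha)|\ge\eta H/2$. Expanding \eqref{eq:approx} at $\alpha$, we obtain
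\[
 \phi'(\alpha)(s-\alpha)+\psi(\alpha)/x\ll H/(\eta B)^2.
\]
This gives \eqref{eq:strip} with $\beta=-\psi(\alpha)/\phi'(\alpha)$.

By Dirichlet's theorem, there are coprime $p,q$ with $1\le q\le\eta^{3/2}B$ and $|q\alpha-p|\le\eta^{-3/2}/B$. In the strip we have $qy-px-q\beta\ll\eta^{-3/2}$, so the integer $r=qy-px$ takes $O(\eta^{-3/2})$ values.
\end{proof}

Fix one of these strips and one of its lines. Fix also all coefficients of $f$ except the coefficients $c_0,\dots,c_{d-2}$ of $1,x,\dots,x^{d-2}$. Let $M$ be the number of choices of $c_0,\dots,c_{d-2}$ for which $f\in\cF(H)$ has an integer zero on the line that satisfies \eqref{eq:range} and \eqref{eq:strip}.

\begin{lemma}\label{lem:M}
We have $M\ll H^{1+\eps}$.
\end{lemma}

\begin{proof}
The integer polynomial $q^df(x,(px+r)/q)$ vanishes identically for at most one choice of the $c_i$. For any other choice, a nonzero integer root divides one of its nonzero coefficients. Each coefficient depends on at most one $c_i$, so the coefficients take $O(H)$ values in all, each bounded by $H^{O(1)}$. By the divisor bound, there are $O(H^{1+\eps})$ possible points on the line. Since $B\ge H$, Lemma~\ref{lem:digits} shows that each point accounts for $O(1)$ choices.
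\end{proof}

\subsection{A refinement for cubic equations}

Lemma~\ref{lem:M} suffices for $d\ge4$. For $d=3$ we need to save a small power of $H$, which we do with a determinant argument in the manner of Bombieri and Pila \cite{BP}.

\begin{lemma}\label{lem:cubic}
If $d=3$, $F$ is irreducible over $\Q$, and $\eta>H^{-1/40}$, then $M\ll H^{19/20}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:digits}, it is enough to count the points that occur as zeros. Choose one pair $(c_0,c_1)$ for each of them. We may assume that there are at least $H^{5/6}$ points. Their first coordinates have the form $x=x_0+qk$ with $0\le x_0<q$ and $k\in\Z$, so $q\ll BH^{-5/6}$. Applying \eqref{eq:strip} to two of the points, we get $p/q-\alpha\ll\eta^{-3}/B$, and then $r/q\ll\eta^{-3}$. Write
\[
 f(x,(px+r)/q)=x\bigl(Q(x)+c_1\bigr)+R+c_0,
\]
where the polynomial $Q$ and the number $R$ do not depend on $c_0,c_1$. Setting $x=0$ shows that $R\ll H\eta^{-9}\le H^{49/40}$. So at each of our points
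\begin{equation}\label{eq:parabola}
 Q(x)+c_1\ll\delta,\qquad\text{where}\quad\delta=H^{49/40}/B\le1.
\end{equation}

As a polynomial in $k$, the product $xQ(x)$ is a cubic whose leading coefficient is the nonzero integer $F(q,p)$. Its values at our points are $O(HB)$. Hence $k$ lies in three intervals of length $O((HB)^{1/3})$. Cut them into pieces of length at most $\theta\delta^{-1/3}$, where $\theta>0$ is a small constant. Cut also wherever $Q$ is a multiple of $H^{1/3}$ in $[-2H,2H]$. The number of pieces is $O((HB\delta)^{1/3}+H^{2/3})=O(H^{3/4})$, and on each piece $c_1$ lies in an interval of length $O(H^{1/3})$. It remains to show that a piece contains $O(H^{1/5})$ of our points.

For four points of one piece, consider the integer determinant with rows $(1,k,k^2,c_1)$. It does not change if we replace $c_1$ by $c_1+Q$ or shift $k$. By \eqref{eq:parabola} it is $O(\theta^3)$, and hence it is zero. So all points of the piece satisfy one relation
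\[
 c_1=(ak^2+bk+c)/e,
\]
where $a,b,c$ and $e\ne0$ are integers bounded by $H^{O(1)}$.

If $a=0$, the left side of \eqref{eq:parabola} is a quadratic in $k$ with leading coefficient $F(q,p)/q$. The number of points is then $O(1+(q\delta)^{1/2})=O(H^{47/240})$.

If $a\ne0$, put $z=2ak+b$. Then $z^2=4aec_1+b^2-4ac$. The integer solutions of $z^2\equiv b^2-4ac\pmod{4ae}$ form a union of $O(H^\eps)$ complete arithmetic progressions. Indeed, let $z_1$ be a solution modulo a prime power $\ell^j$. Then the set of all solutions modulo $\ell^j$ is $\pm z_1+\ell^i\Z$, where $i$ is the least integer with $i+\min\{i,v_\ell(2z_1)\}\ge j$, and we apply the Chinese remainder theorem. Along each progression, $(z^2-b^2+4ac)/(4ae)$ is an integer-valued quadratic polynomial in the parameter, so its leading coefficient has absolute value at least $1/2$. It therefore lies in a given interval of length $O(H^{1/3})$ only $O(H^{1/6})$ times. This gives $O(H^{1/6+\eps})$ points.
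\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:medium}]
By Lemma~\ref{lem:eta}, there are $O(H^{N-1-1/10})$ polynomials with $\eta\le H^{-3/5}$. For any other $F$, there are $O(H^{N-2d})$ ways to choose the remaining coefficients apart from $c_0,\dots,c_{d-2}$. By Lemmas~\ref{lem:lines} and~\ref{lem:M}, this form contributes $O(\eta^{-3/2}H^{N-2d+1+\eps})$ polynomials. By \eqref{eq:etasum}, the forms with $H^{-3/5}<\eta\le t$ contribute
\[
 O\bigl(H^{N-d+2+\eps}(t^{1/2}+H^{-1/10})\bigr).
\]
For $d\ge4$ we take $t$ to be a large constant, and the proof is complete.

For $d=3$ we take $t=H^{-1/40}$, which gives $O(H^{N-1-1/80+\eps})$. By Lemma~\ref{lem:cubic} and \eqref{eq:etasum}, the irreducible forms with $\eta>t$ contribute $O(H^{N-1-1/20})$. Finally, there are $O(H^{3+\eps})$ reducible forms. Indeed, either $a_0a_3=0$, or $\phi$ has a rational root whose numerator divides $a_0$ and whose denominator divides $a_3$, and this root together with $a_0,a_2,a_3$ determines $a_1$. So the reducible forms with $\eta>t$ contribute $O(H^{N-2+3/80+2\eps})$.
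\end{proof}

\section{Counting the soluble equations}\label{sec:count}

We use a theorem of Pila \cite{Pi}: an absolutely irreducible affine variety over $\Q$ of dimension $r\ge1$ and degree $e$ in $\mathbb A^N$ has $O(H^{r-1+1/e+\eps})$ integer points in $[-H,H]^N$, where the implied constant depends only on $N,r,e,\eps$.

\begin{proof}[Proof of Theorem~\ref{th:tail}]
There are $8B$ integer points with $|P|=B\ge1$. Apply Lemma~\ref{lem:digits} with $k=d$ to the larger coordinate. The number of $f\in\cF(H)$ with a zero in the range $T<|P|\le H^{7/5}$ is then
\[
 \ll\sum_{T<B\le H^{7/5}}B\,H^{N-d-1}(1+H/B)^d\ll H^{N-1}T^{2-d}+H^{N-1-1/5}.
\]
For $H^{7/5}<|P|\le H^C$, we apply Proposition~\ref{prop:medium} to $O(\log H)$ values of $B$, and again with $x$ and $y$ interchanged. This gives $O(H^{N-1-1/100})$ polynomials.

It remains to consider $|P|>H^C$. By Lemma~\ref{lem:Z}, every component of $Z$ has dimension at most $N-2$ or is a hypersurface of degree at least $2$. The integer points of a component not defined over $\Q$ lie in its intersection with a conjugate. So Pila's theorem shows that only $O(H^{N-3/2+\eps})$ polynomials in $\cF(H)$ are not general. By Theorem~\ref{th:rigid}, the general polynomials with such a zero come from $O(H^{d+1})$ equivalence classes. The polynomials in one class have the form $\lambda^df((x-a)/\lambda,(y-b)/\lambda)$ with $f$ fixed, so they lie on an irreducible variety of dimension at most $3$ and bounded degree. Their total number is $O(H^{d+4+\eps})$, and $d+4\le N-3$.
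\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
An integer polynomial vanishing at $P\in\Z^2$ is determined by its nonconstant coefficients, which may be arbitrary integers. Counting integer points in a convex set of diameter $O(H)$, we obtain, uniformly in $P$,
\begin{equation}\label{eq:onepoint}
 \#\{f:\|f\|\le H,\ f(P)=0\}=\mu(P)H^{N-1}+O(H^{N-2}).
\end{equation}
Clearly $\mu(P)>0$. Polynomials with $\|f\|\le H$ have height $O(H)$. So comparing \eqref{eq:onepoint} with Lemma~\ref{lem:digits} as $H\to\infty$ gives $\mu(P)\ll|P|^{-d}$ for $P\ne0$. Hence the series for $\sigma$ converges, and its terms with $|P|>T$ add up to $O(T^{2-d})$.

Take $T=H^{1/5}$. Two distinct points impose independent linear conditions on $f$, so $O(T^4H^{N-2})$ polynomials vanish at two points with $|P|\le T$, even when counted once for each such pair of points. By Theorem~\ref{th:tail}, $O(H^{N-1-1/100})$ polynomials have a zero with $|P|>T$. Both assertions follow on summing \eqref{eq:onepoint} over $|P|\le T$.
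\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hasse}]
By Theorem~\ref{th:main}, only the first assertion needs a proof, and we follow the argument of \cite{PV}. Let $\mathcal Y\subset\mathbb A^N_{\Z}$ be the closed subscheme of polynomials whose homogenization of degree $d$ is zero or reducible over an algebraic closure. It has codimension $d-1\ge2$, so it contains a proportion $O(p^{-2})$ of the polynomials modulo a prime $p$. Choose $p_0$ large. If $p\ge p_0$ and the reduction of $f$ is not in $\mathcal Y$, then $f$ has a nonsingular zero modulo $p$ by the Weil bound, and hence a zero in $\Z_p$. For $p<p_0$, a zero in $\Z_p$ exists if $p\mid a_{00}$ and $p\nmid a_{10}$. A real zero exists if $f(0,0)<0<f(1,0)$.

The real condition and the conditions at all $p\le p_1$ hold with a density that is bounded below independently of $p_1$. Ekedahl's sieve \cite{Ek} states that, for a subscheme of codimension at least $2$, the upper density of the integer points reducing into it modulo some prime $p>p_1$ tends to $0$ as $p_1\to\infty$. So all the conditions hold for a positive proportion of $f$.
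\end{proof}

\section{Discussion and open questions}\label{sec:open}

About $74\%$ of the equations of size $h\le35$ are soluble \cite{GG}. Theorem~\ref{th:main} shows that, in each fixed degree $d\ge3$, the corresponding proportion eventually decays like $1/h$. The other feature of the data, that soluble equations have small solutions, persists statistically. By Theorems~\ref{th:main} and~\ref{th:tail}, a search up to $T$ finds all integer solutions for all but a limiting proportion $O(T^{2-d})$ of the soluble equations.

Our results do not certify the insolubility of an individual equation, because Theorem~\ref{th:rigid} does not identify its exceptional classes. We expect that there are none when $C$ is large enough. We have not computed a value of $C$, since the ultrapower argument does not supply one.

The count in Step~1 of Proposition~\ref{prop:TS} rests on the inequality $2d<d^2$, so the method needs at least three points at infinity. It does not apply as it stands to thin families with a single point at infinity, such as the family $y^3+\dots=x^4+\dots$ that contains the equations in Table~1 of \cite{GG}. It would also be interesting to know whether the analogue of Theorem~\ref{th:main} holds when the degree is allowed to grow with the size. Finally, a large rational point need not be close to infinity, and we have not proved the conjecture of Poonen and Voloch for rational points on plane curves of degree $d\ge4$.

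\end{document}
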